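\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\def\eps{\varepsilon}
\def\R{\mathbb{R}}
\def\E{\mathcal{E}_V}
\def\D{\mathcal{D}}
\def\G{\mathcal{G}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\title[Thin holes in the vectorial Bernoulli problem]{Thin holes and cusps in the vectorial Bernoulli problem: the Alt--Phillips limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the Alt--Phillips functionals from the vectorial Bernoulli functional with constant coefficients. Near the linear minimizer $x/r$ of rank $r\ge2$, the zero set can open into a thin hole around the kernel. We prove that, in the limit, a power of the radius of this hole minimizes an Alt--Phillips functional with exponent $2(r-2)/(r+2)$ or $2r/(r+2)$, and that every such minimizer is obtained. The scalar one-phase problem and the obstacle problem are particular cases. For $r\ge3$ we show that the hole closes exactly over the interior of the limiting zero set and, for the second exponent, that the edge of this region is approached by cusps of the vectorial free boundary.
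\end{abstract}

\maketitle

\section{Introduction}

This paper is about the singular part of the free boundary for minimizers of
\[
\E(U)=\int|\nabla U|^2+\big|\{U\neq0\}\big|,\qquad U:\R^d\supset A\to\R^n .
\]
Smoothness at flat points was first proved under sign assumptions on the components \cite{CSY,KL}. These were removed by Spolaor and Velichkov \cite{SV} in the plane, through an epiperimetric inequality, and then in every dimension in \cite{MTV,DT}. It was also discovered in \cite{SV} that the free boundary can end in a cusp, at which $\{U\ne0\}$ has density one.

At points of density one the blow-ups are linear maps \cite{MTV}. The linear maps that occur are characterized in \cite{SiV}. Rectifiability of the singular set and almost everywhere uniqueness of the blow-up are proved in \cite{DESV}. In the scalar two-phase problem, where the rank is one, the zero set near a cusp is governed by a thin obstacle problem (see \cite{DSV,FSV}).

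A linear blow-up does not see the zero set, which collapses onto its kernel. We ask which problem governs the shape of the zero set when the rank $r$ is at least two. The answer turns out to be a scalar, local free boundary problem on the kernel, the one of Alt and Phillips \cite{AP}, with an exponent fixed by the rank. We have not found this relation in the literature.

\subsection{Statements of the main theorems}
Let $r\ge2$, $k\ge1$, $m\ge0$, $d=r+k$ and $n=r+m$. We write points as $(x,y)\in\R^r\times\R^k$. We fix a bounded Lipschitz domain $\Omega\subset\R^k$, a vector $b\in\R^m$ and a number $\mu\ge0$. For small $\eps>0$ we set
\[
(\ell,R)=\begin{cases}(1,\ \eps^{-5/6})&\text{if }r\ge3,\\ (|\log\eps|,\ \eps^{-1})&\text{if }r=2,\end{cases}
\qquad a=(1+\eps^2\ell\mu)^{1/2},
\]
and we consider the affine map and the cylinder
\[
L_\eps(x,y)=\Big(\frac{a\,x}{r},\ \eps\ell\, b\Big),\qquad C_\eps=B_R\times\eps^{-1}\Omega .
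\]
The slow variable is $t=\eps y\in\Omega$. The \emph{hole} of a map $U:C_\eps\to\R^n$ and its slices are
\[
H=\{(x,t):U(x,t/\eps)=0\},\qquad H_t=\{x:(x,t)\in H\}.
\]

To a bounded non-negative $\sigma\in H^1(\Omega)$ we associate the radius $\rho=\sigma^{2/(r+2)}$ and an explicit map $T_\eps[\sigma]$, defined in Subsection \ref{ss:model}. This map equals $L_\eps$ for $|x|=R$, and its slice over $t$ vanishes on a ball of radius $\rho(t)+o(1)$. The limit functional is
\begin{equation}\label{e:G}
\G(\sigma)=\omega_r\int_\Omega\Big(\alpha_r|\nabla\sigma|^2+\beta_r|b|^2\,\sigma^{\frac{2(r-2)}{r+2}}+\mu\,\sigma^{\frac{2r}{r+2}}\Big)\,dt .
\end{equation}
Here $\omega_r=|B_1|$, the power $\sigma^0$ means $\chi_{\{\sigma>0\}}$, and
\[
\alpha_r=\frac{4r}{(r-2)(r+2)^2},\quad \beta_r=r(r-2)\quad\text{for }r\ge3;\qquad \alpha_2=\frac12,\quad\beta_2=2 .
\]

\begin{theo}[The thin limit]\label{t:limit}
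Let $g\in H^1(\Omega)$ be bounded and non-negative. Let $U_\eps$ minimize $\E$ in $T_\eps[g]+H^1_0(C_\eps;\R^n)$, and let $H_\eps$ be its hole. Then
\[
\lim_{\eps\to0}\frac{\E(U_\eps)-\E(L_\eps)}{\eps^{2-k}\ell}=\min\big\{\G(\sigma):\ \sigma\ge0,\ \sigma-g\in H^1_0(\Omega)\big\}.
\]
Every sequence $\eps\to0$ has a subsequence along which, for some minimizer $\sigma$ of the right-hand side and $\rho=\sigma^{2/(r+2)}$,
\[
|H_{\eps,t}|\to\omega_r\rho(t)^r\quad\text{in }L^1(\Omega).
\]
If $r\ge3$, then moreover $\big|H_\eps\,\triangle\,\{|x|<\rho(t)\}\big|\to0$.
\end{theo}

When $\mu=0$ and $b\neq0$, the exponent in \eqref{e:G} is
\[
\begin{array}{c|cccccc}
r&2&3&4&5&6&\ge7\\ \hline
\text{exponent}&0&2/5&2/3&6/7&1&\text{in }(1,2).
\end{array}
\]
So rank two gives the scalar Alt--Caffarelli functional \cite{AC} and rank six gives the obstacle problem. No minimizer of the limit problem is lost.

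\begin{coro}[Every Alt--Phillips minimizer is a thin limit]\label{c:all}
Suppose that exactly one of $b$ and $\mu$ is zero. Let $\sigma$ be a non-negative local minimizer of $\G$ in an open set containing the closure of a ball $\Omega$. Then, for $g=\sigma|_\Omega$, the convergence in Theorem \ref{t:limit} holds for the whole family and the limit is $\sigma$.
\end{coro}

For instance, the singular scalar cone of De Silva and Jerison \cite{DJ} is the limiting profile of holes of vectorial minimizers in $\R^9$.

The next two results hold at fixed small $\eps$ and concern the singular set. In both, $U_\eps$ is a sequence as in Theorem \ref{t:limit} with limit $\sigma$. When $b=0$ we take $m=0$.

\begin{theo}[Exact closing of the hole]\label{t:close}
Let $r\ge3$ and $R_0>0$. Let $K$ be a compact subset of an open set $O\subset\Omega$ on which $\sigma=0$. For small $\eps$, the following holds in $B_{R_0}\times\eps^{-1}K$.
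\begin{itemize}
\item[(i)] If $b\ne0$, then $U_\eps$ has no zeros.
\item[(ii)] If $b=0$ and $\mu>0$, then $U_\eps$ is harmonic and its zero set is a real analytic graph over $y$. Each point of this graph is a singular free boundary point of density one, with a linear blow-up of rank $r$.
\end{itemize}
\end{theo}

We call \emph{cusp} a zero of $U$ at which $\{U\neq0\}$ has Lebesgue density one, although $\{U=0\}$ has positive measure in each of its neighborhoods.

\begin{theo}[Cusps along the limiting free boundary]\label{t:cusp}
Let $r\ge3$, $b=0$ and $\mu>0$. Suppose that $t_0\in\Omega$ lies in the closure of $\{\sigma>0\}$ and in the closure of the interior of $\{\sigma=0\}$. Then, for small $\eps$, the map $U_\eps$ has a cusp $(x_\eps,y_\eps)$, and $\eps y_\eps\to t_0$.
\end{theo}

An example is $\sigma(t)=c\,(t\cdot e)_+^{(r+2)/2}$, where $|e|=1$ and $c$ is chosen so that the Euler--Lagrange equation of the convex functional $\G$ holds. Every point of $\Omega\cap\{t\cdot e=0\}$ is then a limit of cusps.

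These theorems fall short of a regularity theory for an arbitrary minimizer near a singular point. We treat one linear map in each rank, the boundary values are prepared, and the holes converge only in measure. We also do not prove that all cusps lie near $\partial\{\sigma>0\}$.

\subsection{Sketch of the proof of Theorem \ref{t:limit}}
On a slice $\R^r\times\{y\}$, the Dirichlet energy of a vector field is the sum of the squared norms of its divergence and its curl. On the hole the divergence is prescribed. For the map $x/r$ this makes the cost of a hole balance its volume exactly, and what remains is a non-negative deficit. For $r\ge3$ the deficit vanishes only on one curve of radial fields, indexed by the radius of a spherical hole.

When $y$ varies slowly, the slices are forced onto this curve. Its arc length in $L^2$ is a multiple of $\rho^{(r+2)/2}$, which gives the gradient term in $\G$. The last $m$ components must drop to zero on the hole, and this costs its capacity, a multiple of $\rho^{r-2}$. The excess slope $a>1$ costs its volume $\rho^r$.

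The slice identity is the translation method behind the Hashin--Shtrikman bounds \cite{HS}. Its equality cases are the subject of the P\'olya--Szeg\H o and Eshelby conjectures, solved in \cite{KM,Liu}. Slow motion along a family of exact minimizers is a familiar idea for solitons and vortex filaments (see \cite{Manton,CJ}). The iteration used for Theorem \ref{t:close} follows De Giorgi's scheme.

\subsection{Organization of the paper}
Section \ref{s:pre} contains the known facts that we use, the estimates on a single slice and the maps $T_\eps$. Theorem \ref{t:limit} and Corollary \ref{c:all} are proved in Section \ref{s:limit}, and Theorems \ref{t:close} and \ref{t:cusp} in Section \ref{s:sing}.

\section{Preliminary results and computations}\label{s:pre}

Throughout, $\|\cdot\|$ is the $L^2$ norm in the variable $x$, and functions on $B_R$ are extended by zero. Constants do not depend on $\eps$.

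\subsection{Lipschitz regularity and densities}
For the following facts we refer to \cite{MTV}, and for (i) also to \cite{BMPV}.

\begin{lemma}\label{l:known}
Let $U$ be a minimizer of $\E$ in $B_1\subset\R^d$.
\begin{itemize}
\item[(i)] $\|\nabla U\|_{L^\infty(B_{1/2})}\le C\big(1+\|U\|_{L^2(B_1)}\big)$.
\item[(ii)] If minimizers $U_j$ converge to $U$ locally uniformly, then $U_j\to U$ in $H^1_{loc}$ and $\chi_{\{U_j\ne0\}}\to\chi_{\{U\neq0\}}$ in $L^1_{loc}$.
\item[(iii)] At a free boundary point, Weiss' energy is non-decreasing in the radius. Its limit at radius zero is $\omega_d$ times the Lebesgue density of $\{U\ne0\}$.
\end{itemize}
\end{lemma}

We shall use one consequence of (ii) and (iii). If $z_j\to z\in B_1$ and $z_j$ is a zero of $U_j$ at which $\{U_j\neq0\}$ has density one, then $z$ is a zero of $U$ with the same property. Indeed, the Weiss energy of $U$ centered at $z$ is at least $\omega_d$ at every small radius.

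\subsection{The energy of a slice}
We write $|\curl\varphi|^2=\sum_{i<j}(\partial_i\varphi_j-\partial_j\varphi_i)^2$. Two integrations by parts give
\begin{equation}\label{e:divcurl}
\|\nabla\varphi\|^2=\|\dive\varphi\|^2+\|\curl\varphi\|^2\qquad\text{for }\varphi\in H^1(\R^r;\R^r).
\end{equation}

\begin{lemma}[The deficit]\label{l:slice}
Let $1\le a\le2$ and $\varphi\in H^1_0(B_R;\R^r)$. Suppose that $\varphi=-ax/r$ on a measurable set $S\subset B_R$, and put
\[
\D=\|\dive\varphi+a\chi_S\|^2+\|\curl\varphi\|^2 .
\]
Then
\begin{align}
\|\nabla\varphi\|^2&=\D+a^2|S|,\label{e:cal}\\
\big\||x|\nabla\varphi\big\|^2&\le C\big(\|\varphi\|^2+R^2\D\big),\label{e:weight}\\
\|\varphi\|^2&\le C\big(|S|^{\frac{r+2}r}+R^2\D\big)\qquad\text{if }r\ge3.\label{e:l2}
\end{align}
\end{lemma}

\begin{proof}
Almost everywhere on $S$ we have $\dive\varphi=-a$, so \eqref{e:cal} follows from \eqref{e:divcurl}. Applying \eqref{e:divcurl} to $x_j\varphi$ gives
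\[
\|x_j\nabla\varphi\|\le\|x_j\dive\varphi\|+\|x_j\curl\varphi\|+C\|\varphi\|\le 2R\sqrt\D+a\|x_j\chi_S\|+C\|\varphi\|.
\]
Since $a|x|=r|\varphi|$ on $S$, we obtain \eqref{e:weight}.

By Plancherel's theorem, $\|\varphi\|^2=\|\dive\varphi\|_{\dot H^{-1}}^2+\|\curl\varphi\|_{\dot H^{-1}}^2$. If $f$ vanishes outside a set $A$, then the Sobolev and H\"older inequalities give $\|f\|_{\dot H^{-1}}\le C|A|^{1/r}\|f\|$. We use this with $A=S$ for $\chi_S$, and with $A=B_R$ for the two terms of $\D$. This proves \eqref{e:l2}.
\end{proof}

For $\rho\ge0$ we define
\[
\Phi_\rho(x)=-\frac xr\min\Big\{1,\frac{\rho^r}{|x|^r}\Big\}.
\]
This field has zero curl and divergence $-\chi_{B_\rho}$. Also $\partial_\rho\Phi_\rho=-\rho^{r-1}x|x|^{-r}\chi_{\{|x|>\rho\}}$. For $r\ge3$ and $\sigma=\rho^{(r+2)/2}$ we deduce
\begin{equation}\label{e:curve}
\|\Phi_\rho\|=c_r\sigma,\qquad\|\partial_\rho\Phi_\rho\|^2=\frac{r\omega_r}{r-2}\rho^r,\qquad\|\partial_\sigma\Phi_\rho\|^2=\omega_r\alpha_r ,
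\end{equation}
with $c_r>0$. Thus $\sigma\mapsto\Phi_\rho$ is a Lipschitz curve in $L^2$, of class $C^1$ for $\sigma>0$, with constant speed.

\begin{lemma}[Slices with zero deficit]\label{l:rigid}
Let $r\ge3$ and $\varphi\in H^1(\R^r;\R^r)$. Suppose that $\curl\varphi=0$, that $\dive\varphi=-\chi_S$, and that $\varphi=-x/r$ on $S$. Then, for some $\rho\ge0$, we have $\varphi=\Phi_\rho$ and $S=B_\rho$ up to a null set.
\end{lemma}

\begin{proof}
The set $S$ has finite measure, and $\int_S|x|^2\le r^2\|\varphi\|^2<\infty$. We have
\[
\varphi(x)=-\frac1{r\omega_r}\int_S\frac{x-z}{|x-z|^r}\,dz,
\]
because both sides are in $L^2$ and have the same curl and divergence. We multiply by $x$, integrate over $S$ and symmetrize in $x$ and $z$. The result is
\begin{equation}\label{e:virial}
\int_S|x|^2\,dx=\frac1{2\omega_r}\int_S\int_S|x-z|^{2-r}\,dx\,dz .
\end{equation}
The ball $B_\rho$ with $|B_\rho|=|S|$ satisfies \eqref{e:virial} too, by the same computation for $\Phi_\rho$. By the Riesz rearrangement inequality, the right-hand side for $S$ is at most the one for $B_\rho$. Hence $\int_S|x|^2\le\int_{B_\rho}|x|^2$, which forces $S=B_\rho$.
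\end{proof}

Finally, let $\psi\in H^1_0(B_R;\R^m)$ equal $-b$ on a set of measure $\omega_r\rho^r>0$. Schwarz symmetrization and the formula for the capacity of a ball give
\begin{equation}\label{e:cap}
\|\nabla\psi\|^2\ge\begin{cases}r(r-2)\omega_r|b|^2\rho^{r-2}&\text{if }r\ge3,\\ 2\pi|b|^2/\log(R/\rho)&\text{if }r=2.\end{cases}
\end{equation}

\subsection{The rescaled energy}
A map $U\in H^1(C_\eps;\R^n)$ that equals $L_\eps$ for $|x|=R$ will be written as
\[
U(x,y)=\Big(\frac{ax}r+\varphi(x,\eps y),\ \eps\ell\big(b+\psi(x,\eps y)\big)\Big).
\]
We let $\D(t)$ be the deficit of $\varphi(\cdot,t)$ with $S=H_t$. In the Dirichlet energy, the cross term between $L_\eps$ and $U-L_\eps$ is a multiple of $\int\dive_x\varphi=0$. Thus \eqref{e:cal} gives the exact identity
\[
\frac{\E(U)-\E(L_\eps)}{\eps^{2-k}\ell}=\G_\eps(U):=\int_\Omega e(t)\,dt,
\]
where
\begin{equation}\label{e:e}
e=\frac{\D}{\eps^2\ell}+\mu|H_t|+\frac1\ell\|\nabla_t\varphi\|^2+\ell\|\nabla_x\psi\|^2+\eps^2\ell\|\nabla_t\psi\|^2 .
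\end{equation}
All five terms are non-negative.

\subsection{The model maps}\label{ss:model}
Fix $\zeta\in C_c^\infty(B_1)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_{1/2}$, and set $\zeta_R(x)=\zeta(x/R)$. Let $\sigma\in H^1(\Omega)$ be bounded and non-negative.

If $r\ge3$, we put $\rho=\sigma^{2/(r+2)}$ and $\tilde\rho=\max\{\rho,\eps^{1/r}\}$. We define $T_\eps[\sigma]$ by
\[
\varphi=a\zeta_R\Phi_\rho,\qquad\psi=-b\,\zeta_R\min\big\{1,(\tilde\rho/|x|)^{r-2}\big\}.
\]

If $r=2$, we put $\delta=\ell^{-1/4}$. Let $\Theta(s)$ be $0$ for $s\le\delta$, $(s-\delta)^2/(2\delta)$ for $\delta\le s\le2\delta$, and $s-3\delta/2$ for $s\ge2\delta$. We define $T_\eps[\sigma]$ by
\[
\varphi=a\zeta_R\Phi_{\sqrt{\Theta(\sigma)}},\qquad\psi=-b\min\Big\{1,\frac\sigma\delta\Big\}\,\psi_0,\qquad\psi_0(x)=\min\Big\{1,\frac{\log(R/|x|)}{\log(R/\ell)}\Big\}.
\]

For small $\eps$ the slices of the hole are the balls of radius $\rho$, respectively $\sqrt{\Theta(\sigma)}$. In both cases the slice over $t$ is a locally Lipschitz $L^2$-valued function of the number $\sigma(t)$, and it is locally bounded in $H^1(B_R)$. Hence $T_\eps[\sigma]\in H^1(C_\eps)$, and its trace depends only on the trace of $\sigma$.

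\begin{lemma}[Upper bound]\label{l:upper}
$\limsup_{\eps\to0}\G_\eps(T_\eps[\sigma])\le\G(\sigma)$.
\end{lemma}

\begin{proof}
The deficit comes only from $\nabla\zeta_R$, so $\D\le CR^{-r}$. Thus the first term in \eqref{e:e} is $O(\eps^{1/2})$ if $r\ge3$ and $O(1/\ell)$ if $r=2$. The second term is at most $\mu\omega_r\sigma^{2r/(r+2)}$.

Let $r\ge3$. By \eqref{e:curve}, $\|\nabla_t\varphi\|^2\le a^2\omega_r\alpha_r|\nabla\sigma|^2$. Next,
\[
\|\nabla_x\psi\|\le|b|\big(\omega_r\beta_r\tilde\rho^{\,r-2}\big)^{1/2}+CR^{1-r/2}.
\]
Finally $|\nabla\tilde\rho|^2\le C\tilde\rho^{-r}|\nabla\sigma|^2\le C\eps^{-1}|\nabla\sigma|^2$, and therefore
\[
\eps^2\|\nabla_t\psi\|^2\le C\eps^2|\nabla\tilde\rho|^2\int_{\tilde\rho}^R\tilde\rho^{\,2r-6}s^{3-r}\,ds\le C\eps R\,|\nabla\sigma|^2 .
\]
Since $\eps R\to0$, the claim follows.

Let $r=2$. We have $(\Theta')^2=\min\{1,2\Theta/\delta\}$, so $(\Theta')^2\log(1/\Theta)\le\log(2/\delta)$. It follows that
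\[
\|\nabla_t\varphi\|^2\le\frac{\pi a^2}2\,\Theta'(\sigma)^2\log\frac R{\sqrt{\Theta(\sigma)}}\,|\nabla\sigma|^2\le\frac{\pi a^2}2\Big(\ell+\log\frac2\delta\Big)|\nabla\sigma|^2 .
\]
Moreover $\|\nabla\psi_0\|^2=2\pi/\log(R/\ell)$ and $\|\psi_0\|^2\le CR^2/\ell^2$. Hence
\[
\ell\|\nabla_x\psi\|^2\le(2\pi+o(1))|b|^2\chi_{\{\sigma>0\}},\qquad\eps^2\ell\|\nabla_t\psi\|^2\le C\ell^{-1}\delta^{-2}|\nabla\sigma|^2 .
\]
Since $\ell^{-1}\delta^{-2}\to0$, the claim follows again.
\end{proof}

\section{The thin limit}\label{s:limit}

\begin{prop}[Compactness and lower bound]\label{p:lower}
Let $U_\eps\in T_\eps[g]+H^1_0(C_\eps;\R^n)$ satisfy $\G_\eps(U_\eps)\le C$ along a sequence $\eps\to0$. There are a subsequence and a function $\sigma\ge0$, with $\sigma-g\in H^1_0(\Omega)$, such that the holes converge as in Theorem \ref{t:limit} and
\[
\G(\sigma)\le\liminf\G_\eps(U_\eps).
\]
If $r\ge3$, then also $\varphi_\eps\to\Phi_\rho$ in $L^2(B_s\times\Omega)$ for every $s>0$.
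\end{prop}

We first pass to a subsequence along which the lower limit is a limit. The Poincar\'e inequality in $t$ and the bounds on the boundary datum give
\begin{equation}\label{e:tight}
\int_\Omega\|\varphi_\eps\|^2\,dt\le C\ell,\qquad\text{and hence}\qquad\big|H_\eps\cap\{|x|>s\}\big|\le C\ell s^{-2},
\end{equation}
because $|\varphi_\eps|\ge|x|/r$ on $H_\eps$.

It is enough to prove the convergence statements and the inequality
\begin{equation}\label{e:kin}
\omega_r\alpha_r\int_\Omega|\nabla\sigma|^2\le\liminf\frac1\ell\int_\Omega\|\nabla_t\varphi_\eps\|^2 .
\end{equation}
Indeed, the term $\mu|H_t|$ then passes to the limit. The term $\ell\|\nabla_x\psi\|^2$ is handled by \eqref{e:cap} and Fatou's lemma, along a subsequence for which $|H_{\eps,t}|$ converges almost everywhere.

\subsection{Proof of Proposition \ref{p:lower} for $r\ge3$}
By \eqref{e:tight}, the measures $|H_\eps|$ are bounded. By \eqref{e:cal}, the maps $\varphi_\eps$ are then bounded in $H^1(\R^r\times\Omega)$. Up to a subsequence, $\varphi_\eps\to\varphi$ weakly in $H^1$ and strongly in $L^2(B_s\times\Omega)$ for every $s$, and $\chi_{H_\eps}\rightharpoonup\theta$ in $L^2$. Since $\int_\Omega\D\le C\eps^2$, we get
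\[
\curl_x\varphi=0,\qquad\dive_x\varphi=-\theta .
\]

Let $V=x/r+\varphi$ and $H=\{V=0\}$. Passing to the limit in $(ax/r+\varphi_\eps)\chi_{H_\eps}=0$ gives $\theta V=0$, so $\theta=0$ outside $H$. Almost everywhere on $H$ we have $\dive_x\varphi=-1$, so $\theta=1$ there. Thus $\theta=\chi_H$. By \eqref{e:tight}, $|H_\eps|\to|H|$. Together with the weak convergence, this gives $|H_\eps\triangle H|\to0$.

Lemma \ref{l:rigid} applies to almost every slice. Hence $H_t=B_{\rho(t)}$ and $\varphi(\cdot,t)=\Phi_{\rho(t)}$. By \eqref{e:curve}, the function $\sigma=\rho^{(r+2)/2}=\|\varphi\|/c_r$ belongs to $H^1(\Omega)$. Its trace is $g$, because the traces of $\varphi_\eps$ converge in $L^2$ to $\Phi_{g^{2/(r+2)}}$. The chain rule and \eqref{e:curve} give $\|\nabla_t\varphi\|^2=\omega_r\alpha_r|\nabla\sigma|^2$; on $\{\sigma=0\}$ both sides vanish almost everywhere. Weak lower semicontinuity now yields \eqref{e:kin}.\qed

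\subsection{Proof of Proposition \ref{p:lower} for $r=2$}
Here the energy is spread over many scales, and we read the area of the hole from the flux of $\varphi_\eps$. Fix $\nu\in(0,1/2)$ and let $I=(\eps^{-\nu},\eps^{\nu-1})$. Define
\[
f(s,t)=-\int_{\partial B_s}\varphi_\eps(x,t)\cdot\frac x{|x|},\qquad\sigma_\eps(t)=\frac1{\pi(1-2\nu)\ell}\int_If(s,t)\,\frac{ds}s .
\]
Since $\int_Ids/s=(1-2\nu)\ell$, two applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{e:flux}
(1-2\nu)\frac\pi2|\nabla\sigma_\eps|^2\le\frac1\ell\|\nabla_t\varphi_\eps\|^2 .
\end{equation}
For small $\eps$ the trace of $\sigma_\eps$ is $a\Theta(g)$, which tends to $g$. Hence a subsequence converges weakly in $H^1(\Omega)$ and strongly in $L^2(\Omega)$ to a function $\sigma$ with trace $g$.

By the divergence theorem, $\big|f(s,t)-a|H_{\eps,t}\cap B_s|\big|\le\sqrt\pi\,s\sqrt{\D(t)}$. Using \eqref{e:tight} and $\int_\Omega\D\le C\eps^2\ell$, we obtain
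\[
\int_\Omega\big|\pi\sigma_\eps-a|H_{\eps,t}|\big|\,dt\le C\eps^{2\nu}\ell+C\eps^\nu\ell^{1/2}\to0 .
\]
Thus $|H_{\eps,t}|\to\pi\sigma$ in $L^1(\Omega)$. In particular $\sigma\ge0$, and along this subsequence the limit $\sigma$ is the same for every $\nu$. We pass to the limit in \eqref{e:flux} and let $\nu\to0$, which gives \eqref{e:kin}.\qed

\subsection{Proof of Theorem \ref{t:limit}}
Let $\tilde\sigma\ge0$ have trace $g$. Replacing it by $\min\{\tilde\sigma,\sup g\}$ does not increase $\G$, so we may assume that it is bounded. Then $T_\eps[\tilde\sigma]$ is a competitor for $U_\eps$, and Lemma \ref{l:upper} gives $\limsup\G_\eps(U_\eps)\le\G(\tilde\sigma)$. Hence Proposition \ref{p:lower} applies to any sequence $\eps\to0$, and the function $\sigma$ that it provides satisfies
\[
\G(\sigma)\le\liminf\G_\eps(U_\eps)\le\limsup\G_\eps(U_\eps)\le\G(\tilde\sigma)
\]
along the subsequence. Since $\tilde\sigma$ is arbitrary, the theorem follows.\qed

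\subsection{Proof of Corollary \ref{c:all}}
Local minimizers of $\G$ are continuous, and in their positivity set they are subharmonic and real analytic \cite{AC,AP}. We must show that $\sigma$ is the only minimizer in $\Omega$ with its boundary values.

Let $\tilde\sigma$ be another one, extended by $\sigma$ to a slightly larger ball $\Omega'$. Then both functions minimize $\G$ in $\Omega'$. By the maximum principle, each component $A$ of $\{\sigma>0\}\cap\Omega'$ meets $\Omega'\setminus\overline\Omega$. So the set of points of $A$ near which $\sigma=\tilde\sigma$ is open and not empty. It is also closed in $A$, since near a limit point both functions are positive, hence analytic. Thus $\sigma=\tilde\sigma$ on $\{\sigma>0\}$. Exchanging the roles of the two functions, we get $\sigma=\tilde\sigma$.\qed

\section{The singular set}\label{s:sing}

From now on $r\ge3$, so that $\ell=1$. We write $\kappa=\eps R=\eps^{1/6}$. The proof of Theorem \ref{t:close} has two steps. An iteration in the slow variable makes $U_\eps-L_\eps$ smaller than any power of $\eps$. A local lemma then removes the hole altogether.

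\subsection{Removal of small holes}
We write $\dive'U=\sum_{i\le r}\partial_{x_i}U_i$.

\begin{lemma}\label{l:gap}
For every $M>0$ there is $c_0>0$ with the following property. Let $U$ minimize $\E$ in $B_1\subset\R^d$, and let $\tau\in(0,1)$. Let $P$ be an affine map with
\[
|P(0)|+|\nabla P|\le M,\qquad\dive'P\ge1+\tau,\qquad\sup_{B_1}|U-P|\le c_0\tau^3 .
\]
Then $\{U=0\}\cap B_{1/2}$ has measure zero, and $U$ is harmonic in $B_{1/2}$.
\end{lemma}

\begin{proof}
Let $v(s)=|\{U=0\}\cap B_s|$, and let $h_s$ be the harmonic function in $B_s$ with the trace of $U$. Suppose that $\sup_{B_1}|U-P|\le\delta\le\tau^3$, with $\delta$ small.

\emph{Step 1: the hole is exponentially small.} By minimality,
\begin{equation}\label{e:repl}
\int_{B_s}|\nabla(U-h_s)|^2\le v(s).
\end{equation}
By \eqref{e:divcurl} on each slice, the left-hand side is at least $\int_{B_s}(\dive'(U-h_s))^2$. Since $\nabla U=0$ almost everywhere on $\{U=0\}$, we get
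\[
\int_{\{U=0\}\cap B_s}\big((\dive'h_s)^2-1\big)\le0 .
\]
We have $|h_s-P|\le\delta$. So interior estimates give $\dive'h_s\ge1+\tau/2$ in $B_{s-w}$, where $w=C\delta/\tau$. The integrand is therefore at least $\tau$ in $B_{s-w}$, and it is at least $-1$ everywhere. Hence
\[
\tau\,v(s-w)\le v(s)-v(s-w).
\]
Iterating from $s=1$, and using $\tau^2/\delta\ge\delta^{-1/3}$, we find
\begin{equation}\label{e:exp}
v(3/4)\le C\exp(-c\tau^2/\delta)\le C\exp(-c\delta^{-1/3}).
\end{equation}

\emph{Step 2: improvement at a smaller scale.} Put $h=h_{3/4}$. Both $U$ and $h$ are Lipschitz in $B_{1/2}$, with constant $C(M)$. So \eqref{e:repl} and the Poincar\'e inequality give $\sup_{B_{1/4}}|U-h|\le Cv(3/4)^{1/(d+2)}$. Let $P'$ be the first order Taylor polynomial of $h$ at the origin. Then $|\nabla P'-\nabla P|\le C\delta$, and
\[
\sup_{B_\vartheta}|U-P'|\le C\delta\vartheta^2+C\exp(-c\delta^{-1/3})\le\frac{\vartheta\delta}2 ,
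\]
if we first fix $\vartheta$ small and then take $\delta$ small.

\emph{Step 3: iteration.} Suppose that $U(0)=0$. Step 2 can be applied successively to the maps $U(\vartheta^j\,\cdot)/\vartheta^j$, with $\delta_j=2^{-j}c_0\tau^3$. Indeed, the affine approximations are at most $\delta_j$ at the origin, and their gradients change in total by at most $Cc_0\tau^3$. So they remain bounded, and their divergence $\dive'$ stays above $1+\tau/2$. By \eqref{e:exp}, the proportion of $\{U=0\}$ in $B_{3\vartheta^j/4}$ tends to zero.

After decreasing $c_0$, the same argument applies in the ball of radius $1/2$ around any zero of $U$ in $B_{1/2}$. Thus $\{U=0\}\cap B_{1/2}$ has no point of density one, and so it is a null set. Finally \eqref{e:repl} gives $U=h_{1/2}$ in $B_{1/2}$.
\end{proof}

\subsection{A Caccioppoli inequality in the slow variable}
We drop the index $\eps$ from $\varphi,\psi,H,e$, and we set $s(t)=\|\varphi(\cdot,t)\|$. Then $|\nabla s|^2\le e$.

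\begin{lemma}\label{l:cacc}
For every Lipschitz function $\eta:\Omega\to[0,1]$ with compact support,
\[
\int_\Omega\eta^2e\le C\int_\Omega|\nabla\eta|^2\big(s^2+\kappa^2e\big).
\]
\end{lemma}

\begin{proof}
Let $\lambda=1-\eta^2/2$. We shrink each slice by the factor $\lambda(t)$, that is, we consider
\[
\varphi_\lambda(x,t)=\lambda\,\varphi(x/\lambda,t),\qquad\psi_\lambda(x,t)=\psi(x/\lambda,t).
\]
This pair has the same boundary values as $(\varphi,\psi)$, and the slices of its hole are $\lambda H_t$. The quantities $\D$ and $|H_t|$ are multiplied by $\lambda^r$, and $\|\nabla_x\psi\|^2$ by $\lambda^{r-2}$. Furthermore
\begin{align*}
\|\nabla_t\varphi_\lambda\|&\le\lambda^{r/2}\big(\lambda\|\nabla_t\varphi\|+|\nabla\lambda|\,\|\varphi-x\cdot\nabla_x\varphi\|\big),\\
\|\nabla_t\psi_\lambda\|&\le\lambda^{r/2}\|\nabla_t\psi\|+\lambda^{r/2-1}|\nabla\lambda|\,\|x\cdot\nabla_x\psi\|.
\end{align*}
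Put $N=\|\varphi-x\cdot\nabla_x\varphi\|^2+\eps^2\|x\cdot\nabla_x\psi\|^2$. Since $r\ge3$ and $\lambda\le1$, the new energy density satisfies
\[
e_\lambda\le\lambda\big(\sqrt e+|\nabla\lambda|\sqrt N\big)^2\le\Big(1-\frac{\eta^2}2\Big)e+2\eta|\nabla\eta|\sqrt{eN}+|\nabla\eta|^2N .
\]
By minimality $\int e\le\int e_\lambda$, and so $\int\eta^2e\le20\int|\nabla\eta|^2N$. Finally, \eqref{e:weight} gives
\[
N\le C\big(s^2+R^2\D+\eps^2R^2\|\nabla_x\psi\|^2\big)\le C(s^2+\kappa^2e).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{t:close}}
By compactness we may work near one point of $K$. We fix concentric balls $B_\varrho\subset B_{3\varrho}\Subset O$ around it.

\emph{Step 1: a superlinear estimate.} If $b\ne0$, then \eqref{e:cap} gives $e\ge c|H_t|^{(r-2)/r}$. If $\mu>0$, then $e\ge\mu|H_t|$. In either case, \eqref{e:l2} yields
\begin{equation}\label{e:s}
s^2\le C|H_t|^{\frac{r+2}r}+C\kappa^2e\le Ce^{2/\gamma}+C\kappa^2e
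\end{equation}
for some $\gamma\in(0,2)$. So at almost every $t$, either $s^2\le C\kappa^2e$ or $s^\gamma\le Ce$.

Let $B$ be a ball with the same center and radius between $\varrho$ and $2\varrho$, and put $Z(B)=\int_B(e+s^2)$. Fix $p=2+4/k$. The Sobolev inequality gives $\|s\|_{L^p(B)}^2\le CZ(B)$. Write $2=\vartheta\gamma+(1-\vartheta)p$ with $\vartheta\in(0,1)$, and apply H\"older's inequality on the set where $s^\gamma\le Ce$. We obtain
\begin{equation}\label{e:super}
\int_Bs^2\le CZ(B)^{1+\delta}+C\kappa^2Z(B),\qquad\delta=(1-\vartheta)\Big(\frac p2-1\Big)>0 .
\end{equation}

\emph{Step 2: iteration.} Let $Z_j=Z(B_{\varrho(1+2^{-j})})$. Lemma \ref{l:cacc} and \eqref{e:super} give
\[
Z_{j+1}\le C_14^j\big(Z_j^{1+\delta}+\kappa^2Z_j\big).
\]
We claim that $Z_0\to0$ as $\eps\to0$. On $B_{3\varrho}$ we have $|H_t|\to0$ and $\kappa^2e\to0$ in $L^1$. So $s\to0$ in measure there, by \eqref{e:s}. As $s$ is bounded in $H^1(\Omega)$, it tends to zero in $L^2(B_{3\varrho})$. Lemma \ref{l:cacc} then proves the claim.

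Fix any $\Lambda\ge4^{1/\delta}$, and let $J$ be the largest integer with $4^J\le1/\kappa$. For small $\eps$ we have $Z_0\le1$, $C_1Z_0^\delta\le1/(2\Lambda)$ and $C_1\kappa\le1/(2\Lambda)$. By induction, $Z_j\le Z_0\Lambda^{-j}$ for $j\le J$. Therefore
\[
Z(B_\varrho)\le\Lambda^{-J}\le(4\kappa)^{\log_4\Lambda}.
\]
Since $\Lambda$ is arbitrary, $Z(B_\varrho)=O(\eps^q)$ for every $q$.

\emph{Step 3: conclusion.} The Poincar\'e inequality in $B_R$ gives $\eps^2\|\psi\|^2\le C\kappa^2e$. Hence
\[
\int_{B_R\times\eps^{-1}B_\varrho}|U_\eps-L_\eps|^2\le C\eps^{-k}Z(B_\varrho)=O(\eps^q)\qquad\text{for every }q .
\]
By Lemma \ref{l:known}(i), the maps $U_\eps$ are uniformly Lipschitz in $B_{R_0+3}\times\eps^{-1}B_{3\varrho/4}$. By interpolation,
\[
\sup_{B_{R_0+2}\times\eps^{-1}B_{\varrho/2}}|U_\eps-L_\eps|=O(\eps^q)\qquad\text{for every }q .
\]

If $b\neq0$, this proves (i), since $|L_\eps|\ge\eps|b|$.

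If $b=0$ and $\mu>0$, then $\dive'L_\eps=a\ge1+\eps^2\mu/3$. We apply Lemma \ref{l:gap}, with $\tau=\eps^2\mu/3$, in the unit balls centered in $B_{R_0+1}\times\eps^{-1}B_{\varrho/4}$. It follows that $U_\eps$ is harmonic around these centers and that $|\nabla U_\eps-\nabla L_\eps|=O(\eps^q)$. So each slice has exactly one zero in $B_{R_0}$, at which $\nabla_xU_\eps$ is invertible. The analytic implicit function theorem gives (ii).\qed

\subsection{Proof of Theorem \ref{t:cusp}}
Here $m=0$, and $\sigma$ is continuous. Let $B\Subset\Omega$ be a ball centered at $t_0$. It suffices to show that every subsequence has a further subsequence along which $U_\eps$ has a cusp over $\eps^{-1}B$.

Choose two balls $B^0$ and $B^1=B^0+v$ in $B$. We require that $\overline{B^0}$ lies in the interior of $\{\sigma=0\}$ and that $\overline{B^1}\subset\{\sigma>0\}$.

\emph{Step 1: choice of a segment.} Let $\bar s(t)^2$ be the mean of $s^2$ over $B_{2\eps}(t)$. Then $|\nabla\bar s|^2$ is at most the mean of $|\nabla s|^2$, so $\bar s$ is bounded in $H^1(B)$. By Fubini's theorem and the one-dimensional Sobolev inequality, there are a constant $C_2$ and sets $A_\eps\subset B^0$ with $|A_\eps|\ge|B^0|/2$ such that
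\[
\bar s\le C_2\quad\text{on the segment }[p,p+v],\qquad\text{for every }p\in A_\eps .
\]

Let $\eps y$ belong to such a segment and let $|x|=R_0$. In the unit ball around $z=(x,y)$, the $L^2$ norm of $U_\eps-L_\eps$ is at most $CC_2$. By Lemma \ref{l:known}(i), $|\nabla U_\eps|\le CR_0$ in $B_{1/2}(z)$ when $R_0\ge1+C_2$. If $U_\eps(z)=0$, then $|U_\eps-L_\eps|\ge R_0/(2r)$ on a ball whose radius does not depend on $R_0$. This is impossible for large $R_0$. We fix such an $R_0$, larger than $\sup_B\rho$. Then $U_\eps$ has no zeros with $|x|=R_0$ over these segments.

By Proposition \ref{p:lower} and the continuity of $\rho$, the function
\[
t\mapsto\frac1{|B_{2\eps}|}\int_{B_{2\eps}(t)}\int_{B_{R_0+2}}\big|\varphi_\eps(x,t')-\Phi_{\rho(t)}(x)\big|^2\,dx\,dt'
\]
tends to zero in $L^1(B^1)$. We choose $p_\eps\in A_\eps$ so that its value at $p_\eps+v$ tends to zero. Along a subsequence, $p_\eps+v\to t_1\in\overline{B^1}$. By Lemma \ref{l:known}(i),
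\[
U_\eps\big(x,\ y+(p_\eps+v)/\eps\big)\to U_\infty(x,y):=\frac xr+\Phi_{\rho(t_1)}(x)
\]
locally uniformly in $B_{R_0+2}\times B_2$. The zero set of $U_\infty$ is a solid cylinder of positive radius. So $\{U_\infty\neq0\}$ has density at most $1/2$ at every zero. By the remark after Lemma \ref{l:known}, for small $\eps$ the slice $\overline{B_{R_0}}\times\{(p_\eps+v)/\eps\}$ contains no zero of $U_\eps$ of density one.

\emph{Step 2: a degree argument.} Let $\Sigma=\overline{B_{R_0}}\times\eps^{-1}[p_\eps,p_\eps+v]$, and let $Y$ be the set of zeros of $U_\eps$ in $\Sigma$. Let $Y_0\subset Y$ consist of the points that have a neighborhood in $\R^d$ in which $\{U_\eps=0\}$ is a null set. Then $Y_0$ is open in $Y$, and $\{U_\eps\ne0\}$ has density one at each of its points.

Suppose that $\Sigma$ contains no cusp. A limit of points of $Y_0$ has density one and is not a cusp, so it belongs to $Y_0$. Thus $Y_0$ and $Y\setminus Y_0$ are disjoint compact sets, and neither meets $\{|x|=R_0\}$. Choose a relatively open set $W\subset\Sigma$, away from $\{|x|=R_0\}$, with $Y_0\subset W$ and $Y\cap\overline W=Y_0$. By homotopy invariance, the degree at $0$ of $U_\eps(\cdot,y)$ on the slice of $W$ is constant along the segment.

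Over $p_\eps$, Theorem \ref{t:close} shows that all zeros belong to $Y_0$. There $U_\eps$ is close to $x/r$, so the degree is one. Over $p_\eps+v$, the set $Y_0$ has no points by Step 1, so the degree is zero. This contradiction shows that $\Sigma$ contains a cusp.\qed

\end{document}
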